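\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{The one-sided stable Bernstein theorem in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chodosh and Li showed that a complete two-sided stable minimal hypersurface of $\R^4$ is a hyperplane. We remove the two-sidedness assumption: there is no complete one-sided stable minimal immersion of a $3$-manifold into $\R^4$. Nothing is assumed about properness, topology or volume growth. We also prove that one-sided minimal hypersurfaces of finite index in $\R^4$ have finite total curvature, and we obtain curvature estimates for one-sided stable minimal hypersurfaces of closed $4$-manifolds. The proof builds normal variations out of twisted spinors and uses the Callias index theorem.
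\end{abstract}

\maketitle

On a two-sided minimal hypersurface every function defines a normal variation. On a one-sided hypersurface the variations are sections of a nontrivial line bundle, so stability is a much weaker condition. It does not even pass to covers: the helicoid is unstable, but it covers a stable M\"obius strip in a quotient of $\R^3$ by a translation. Nevertheless, in 2006 Ros proved:

\begin{theorem}[\cite{Ros}]
There is no complete one-sided stable minimal surface immersed in $\R^3$.
\end{theorem}

The two-sided problem is now well understood. Complete two-sided stable minimal hypersurfaces are flat in $\R^3$ \cite{dCP,FCS,Pog}, in $\R^4$ by Chodosh and Li \cite{CL} (see \cite{CLaniso,CMR,CCMMR} for other proofs), and in $\R^5$, $\R^6$ and $\R^7$ \cite{CLMS,Mazet,HLW}. Among the open problems listed in Chodosh's survey \cite[\S 13]{Cho} is:

\begin{question}\label{quest}
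Are there complete one-sided stable minimal immersions $M^d\to\R^{d+1}$ with $d\geq3$?
\end{question}

To our knowledge, Ros's theorem is the only answer in the literature for any given dimension. We settle the case $d=3$.

\begin{theorem}\label{thmstable}
There is no complete one-sided stable minimal immersion $M^3\to\R^4$.
\end{theorem}

Together with \cite{CL}, this shows that every complete connected stable minimal hypersurface immersed in $\R^4$ is a hyperplane. A curvature estimate follows, with no area bound and no condition on the normal bundle:

\begin{corollary}\label{corcurv}
Let $N^4$ be a closed Riemannian manifold. There is a constant $C=C(N)$ such that every compact stable minimal immersion $M^3\to N^4$, one-sided or two-sided, satisfies
\[|A|(p)\,\min\{1,d_M(p,\partial M)\}\leq C\qquad\text{for all }p\in M.\]
\end{corollary}

Theorem \ref{thmstable} is deduced from a structure theorem for hypersurfaces of finite index.

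\begin{theorem}\label{thmindex}
Let $x:M^3\to\R^4$ be a complete connected one-sided minimal immersion of finite Morse index $I$. Then $x$ is proper and $M$ has $k\leq 6I+6$ ends. Each end is the graph of a bounded function over the exterior of a ball in a hyperplane. Moreover
\[\int_M|A|^3<\infty\qquad\text{and}\qquad \vol\big(x^{-1}(B_R)\big)\leq \tfrac{4\pi}{3}kR^3\quad\text{for all }R>0.\]
\end{theorem}

For two-sided hypersurfaces this is due to Chodosh and Li \cite{CL}, building on Tysk \cite{Tysk} and Li \cite{Li}. Conversely, finite total curvature implies finite index, by \cite[Theorem 5]{CL} applied to the two-sided cover.

The main step is to show that a stable end has density at most $20/11$ at infinity. This number is less than $2$, so the end is eventually embedded and therefore two-sided. As in \cite{CLaniso}, we work on long bands in the conformal metric of Gulliver and Lawson \cite{GL}. The $\mu$-bubbles used in \cite{CLaniso} require a positive Jacobi function, which is not available here. Instead we observe that the two-sided cover carries a quaternionic structure on its spinors, for which twelve of the sixteen quadratic expressions in a spinor and its conjugate are odd. These are admissible normal variations, and they give a spectral gap for twisted Dirac operators. An end of large density would carry a line bundle of small curvature and nonzero degree, which the gap forbids.

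Bounding area by twisting with almost flat bundles is Gromov's K-area idea \cite{GroK}. The use of Callias operators to prove Gromov's band inequalities \cite{GroM} is due to Zeidler \cite{Zei} and Cecchini \cite{Cec}. Spinorial proofs of the two-sided stable Bernstein theorem were recently given in $\R^3$ by Stryker \cite{Str}, and in $\R^4$ in \cite{Spin}.

Section \ref{sectools} fixes notation and states the results we quote. Section \ref{sectop} controls the topology of the ends. In Section \ref{seccyl} we write the stability inequality in the conformal metric, in Section \ref{secgap} we prove the spectral gap, and in Section \ref{secflux} we derive the density bound. Theorem \ref{thmindex} is proved in Section \ref{secindex}. Theorem \ref{thmstable} and Corollary \ref{corcurv} are proved in Section \ref{secstable}.

\section{Stability, monotonicity and the Callias index theorem}\label{sectools}

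Let $x:M^3\to\R^4$ be a complete connected minimal immersion with induced metric $g_0$. Let $\tilde M\to M$ be the double cover formed by the unit normals, $\iota$ its deck involution, $\nu$ its tautological unit normal and $A$ its shape operator. The manifold $\tilde M$ is orientable and $\iota$ reverses its orientation. We write $\tilde U$ for the preimage of $U\subset M$.

Normal variations of $M$ correspond to \emph{odd} functions on $\tilde M$, those with $f\circ\iota=-f$. The \emph{index} of $M$ is the index of
\[Q(f)=\int_{\tilde M}|\nabla f|^2-|A|^2f^2\]
on odd compactly supported functions. An open set $U\subset M$ is \emph{stable} if $Q\geq0$ on those supported in $\tilde U$. If the index is finite, then the complement of some compact set is stable.

For a closed cooriented surface $\Sigma\subset M$ with unit conormal $\eta$, and for $y\notin x(\Sigma)$, set
\[\Phi_y(\Sigma)=\int_\Sigma\frac{\la x-y,\eta\ra}{|x-y|^3}.\]
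The monotonicity formula states that, for a smooth compact domain $U\subset M$ and $y\notin x(\partial U)$,
\begin{equation}\label{mono}
\Phi_y(\partial U)=4\pi\,\#\big(U\cap x^{-1}(y)\big)+3\int_U\frac{\la x-y,\nu\ra^2}{|x-y|^5}.
\end{equation}
The Michael--Simon inequality \cite{MS} gives $\|u\|_{L^6}\leq C\|du\|_{L^2}$ for $u\in C_c^\infty(M)$. It also gives a uniform positive lower bound for the volume of intrinsic unit balls.

From the two-sided theory we need the following.

\begin{theorem}[\cite{SSY,Alm,Sim}]\label{thmSSY}
If a relatively compact intrinsic ball $B(p,R)$ in a two-sided stable minimal hypersurface of $\R^4$ has volume at most $\Lambda R^3$, then $|A|(p)\leq C(\Lambda)/R$. A stable minimal cone over a closed connected embedded surface of $\mathbb S^3$ is a hyperplane.
\end{theorem}

The next statement is the Callias index theorem in the form proved by Anghel, combined with the index formula on surfaces.

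\begin{theorem}[\cite{Ang}]\label{thmCallias}
Let $Y$ be a complete spin $3$-manifold, and let $D$ be its Dirac operator twisted by a Hermitian line bundle $L$ with connection. Let $Y_0\subset Y$ be a smooth compact domain, and let $\phi$ be a smooth real function with $|\phi|=1$ outside the interior of $Y_0$. Let $\Sigma$ be the part of $\partial Y_0$ where $\phi=1$. Then $D+i\phi$ is Fredholm on $L^2$, and its index is $\deg(L|_\Sigma)$ up to sign.
\end{theorem}

\section{Harmonic forms and the topology of the ends}\label{sectop}

From now on $M$ is complete, connected and one-sided, and has finite index $I$. Let $\mathcal H$ be the space of $L^2$ vector fields on $M$ whose dual $1$-form is closed and coclosed. Let $\mathcal H_0$ be the subspace of those $X$ for which $\nabla X$ commutes with $A$.

The following lemma uses Savo's version \cite{Savo} of the test functions of Ros, and follows Li \cite[\S\S 4--5]{Li}. We give the proof because \cite{Li} assumes two-sidedness and finite total curvature.

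\begin{lemma}\label{lemharm}
We have $\dim\mathcal H/\mathcal H_0\leq6I$ and $\dim\mathcal H_0\leq5$.
\end{lemma}

\begin{proof}
For $X\in\mathcal H$, the map $f=X\wedge\nu:\tilde M\to\Lambda^2\R^4$ is odd. View $X$ as an $\R^4$-valued function. The Bochner, Gauss and Codazzi equations give $\Delta X=-2A^2X+2\la A,\nabla X\ra\nu$. Also $\Delta\nu=-|A|^2\nu$. Hence
\[\mathcal Lf:=\Delta f+|A|^2f=-2\sum_i\nabla_{e_i}X\wedge Ae_i.\]
The right side is orthogonal to $f$. Since $\nabla X$ is symmetric, it vanishes identically exactly when $X\in\mathcal H_0$. In particular the six components $f_l$ of $f$ satisfy
\begin{equation}\label{savo}
\sum_l Q(\chi f_l)=\int_{\tilde M}|\nabla\chi|^2|X|^2\qquad\text{for }\chi\in C_c^\infty(M).
\end{equation}

Let $F$ be an $I$-dimensional space of odd compactly supported functions on which $Q$ is negative definite. Then $Q\geq0$ on its $Q$-orthogonal complement $F^\perp$. Impose on $X$ the $6I$ linear conditions $\int u\,\mathcal Lf_l=0$ for $u\in F$. Take cutoffs $\chi_j$ equal to $1$ on larger and larger balls, with $|\nabla\chi_j|\leq1/j$. For large $j$ we have $\chi_jf_l\in F^\perp$, so $Q(\chi_jf_l)\to0$ by \eqref{savo}. The Cauchy--Schwarz inequality on $F^\perp$ gives $\int u\,\mathcal Lf_l=0$ for all $u\in F^\perp$. Thus $\mathcal Lf=0$, which proves the first claim.

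There is a point of $M$ with three distinct principal curvatures. Otherwise an open piece of $M$ would lie in a hyperplane or a catenoid, by \cite[\S4]{dCD}. By analyticity so would all of $M$, and $M$ would be two-sided.

Near such a point choose a principal frame $(e_i)$. For $X\in\mathcal H_0$ we have $\nabla_{e_i}X=\mu_ie_i$ with $\mu_1+\mu_2+\mu_3=0$. For $j\neq i$, the Ricci identity expresses $e_j(\mu_i)$ linearly in terms of $X$ and $\mu$. The trace condition then does the same for $e_i(\mu_i)$. So $X$ is determined near the point by the five numbers $(X,\mu_1,\mu_2)$ at that point. By analyticity it is determined everywhere.
\end{proof}

The next fact is a standard consequence of the Sobolev inequality, see \cite{CSZ,Car}.

\begin{lemma}\label{lemH1}
We have $\dim H^1_c(M;\R)\leq 6I+5$. In particular $M$ has $k\leq6I+6$ ends.
\end{lemma}

\begin{proof}
Write a closed compactly supported $1$-form as $\beta=\omega+du$, where $du$ is its orthogonal projection to the $L^2$ closure of $dC_c^\infty(M)$. Then $\omega$ is dual to an element of $\mathcal H$, and we may take $u\in L^6$. If $\omega=0$, then $u$ is locally constant outside a compact domain. It vanishes on the unbounded components of the complement, because they have infinite volume. Hence $[\beta]=0$ in $H^1_c$. So $H^1_c$ injects into $\mathcal H$. Finally, $k$ ends give $k-1$ independent classes in $H^1_c$.
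\end{proof}

By Lemma \ref{lemH1} we can fix a compact set $K_0\subset M$ such that:
\begin{itemize}
\item $M\setminus K_0$ is stable and has exactly $k$ unbounded components;
\item every closed compactly supported $1$-form which vanishes on $K_0$ is exact on $M$.
\end{itemize}
For the second property, let $K_0$ contain finitely many loops which detect the image of $H^1_c(M;\R)$ in $H^1(M;\R)$.

Call a smooth compact connected domain $K$ \emph{large} if its interior contains $K_0$ and its complement has no bounded component. Large domains exhaust $M$. The closures of the $k$ components of $M\setminus K$ are the \emph{ends outside $K$}.

\begin{lemma}\label{lemband}
Let $K$ and $K'$ be large, with $K$ in the interior of $K'$. Let $E$ be an end outside $K$, and set $W=E\cap K'$. Then $\partial W$ has exactly two components, $\partial_0W=\partial E$ and $\partial_1W=\partial E'$, where $E'$ is an end outside $K'$. Every closed $1$-form with compact support in the interior of $W$ equals $du$ for a function $u$ which is constant on each $\partial_iW$.
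\end{lemma}

\begin{proof}
Suppose $\partial E$ is disconnected. Since $K$ and $E$ are connected, some loop crosses a component of $\partial E$ exactly once. A Thom form of that component is then closed, compactly supported away from $K_0$, and not exact. This contradicts the choice of $K_0$. The same argument applies to the unique end $E'$ outside $K'$ contained in $E$. The last claim now follows from the choice of $K_0$.
\end{proof}

\section{Stability in the cylindrical metric}\label{seccyl}

Fix $y\notin x(M)$ and set
\[r=|x-y|,\qquad t=\log r,\qquad g=r^{-2}g_0,\qquad s=\la x-y,\nu\ra/r.\]
The metric $g$ is complete, since $r$ grows at most linearly in the $g_0$-distance. It is the metric induced on $M$ by the product metric of $\R\times\mathbb S^3\cong\R^4\setminus\{y\}$. In Sections \ref{seccyl} to \ref{secflux}, norms, derivatives and integrals refer to $g$ unless stated otherwise. We write $v_t=\la v,\nabla t\ra$ for a tangent vector $v$.

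The second fundamental form of $M$ in the cylinder is $a+sg$, where $a$ is the traceless tensor whose associated endomorphism is $rA$. The field $\partial_t$ is parallel and has normal component $s$, so
\begin{equation}\label{hess}
|\nabla t|^2=1-s^2,\qquad \Hess t=sa+s^2g,\qquad\Delta t=3s^2.
\end{equation}
The flux of $\nabla t$ through a surface $\Sigma$ is $\Phi_y(\Sigma)$. The ambient sectional curvature of an orthonormal pair $v,w$ tangent to $M$ is $1-v_t^2-w_t^2$. The Gauss equation therefore gives
\begin{equation}\label{ric}
\Ric=(1+3s^2)g-dt^2+sa-a^2,\qquad\scal=2+10s^2-|a|^2.
\end{equation}

Call a vector field $T$ on $\tilde M$ odd if $\iota_*T=-T$.

\begin{lemma}\label{lemthree}
Let $u$ be an odd function, $T$ an odd vector field and $n$ any vector field on $\tilde M$. Assume that they are Lipschitz, with compact support over $M\setminus K_0$. Then
\begin{align}
0&\leq\int|\nabla u|^2+\big(\tfrac14+\tfrac54s^2-|a|^2\big)u^2,\label{ineqS}\\
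0&\leq\int|\nabla T|^2+|aT|^2+2s\,a(T,T)-T_t^2+\big(\tfrac54+\tfrac{13}4s^2-|a|^2\big)|T|^2,\label{ineqT}
\end{align}
and
\begin{multline}\label{ineqN}
\int|\curl n|^2+(\dv n)^2\\
=\int|\nabla n|^2-|an|^2+s\,a(n,n)-n_t^2+(1+3s^2)|n|^2.
\end{multline}
\end{lemma}

\begin{proof}
We have $\Delta_{g_0}r^{-1/2}=-(\frac14+\frac54s^2)r^{-5/2}$. So the right side of \eqref{ineqS} equals $Q(r^{-1/2}u)$.

Complete $\partial_t$ to an orthonormal frame of $\R\times\mathbb S^3$, using either left-invariant or right-invariant vector fields of $\mathbb S^3$. The four components of $T$ in either frame are odd functions. Their derivatives in a direction $v$ are the components of $\bar\nabla_vT\pm v'\times T'$. Here $\bar\nabla$ is the connection of the cylinder, a prime denotes the part tangent to $\mathbb S^3$, and the two frames give opposite signs. Averaged over the two frames, the sum of the squared gradients of the components is therefore
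\[|\nabla T|^2+|aT+sT|^2+\sum_{i=1}^3|e_i'\times T'|^2.\]
Let $e_4$ be the unit normal in the cylinder. We have $|T'|^2=|T|^2-T_t^2$, $|e_4'|^2=1-s^2$ and $\la e_4',T'\ra=-sT_t$. Hence
\[\sum_{i=1}^3|e_i'\times T'|^2=2|T'|^2-|e_4'\times T'|^2=(1+s^2)|T|^2-T_t^2.\]
Summing \eqref{ineqS} over the components and averaging gives \eqref{ineqT}.

Identity \eqref{ineqN} is the Bochner formula together with \eqref{ric}.
\end{proof}

\section{A spectral gap for twisted Dirac operators}\label{secgap}

Identify $\R^4$ with the quaternions $\mathbb H$. Let $S=\tilde M\times\mathbb H$, with the complex structure given by right multiplication by $\mathbf i$. A tangent vector $v$ acts on $S$ by left multiplication $c(v)$ by the imaginary quaternion $r^{-1}dx(v)\bar\nu$. This makes $S$ a spinor bundle for $(\tilde M,g)$. Its spin connection is the unique $\mathrm{Sp}(1)$-connection for which $c$ is parallel.

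The map $(p,\sigma)\mapsto(\iota p,\sigma\mathbf j)$ is an antilinear isometry of $S$ with square $-1$. It changes $c$ to $-c$, because $\nu$ is odd, and so it preserves the connection. The operators $\gamma(v)=ic(v)$ are Hermitian. We orient $\tilde M$ so that $\gamma_1\gamma_2=i\gamma_3$ in positive orthonormal frames.

Let $W$ be as in Lemma \ref{lemband}. A \emph{Real line bundle} on $\tilde W$ is a Hermitian line bundle $L$ with connection, together with an antilinear isometric involution which covers $\iota$ and preserves the connection. Let $D$ be the Dirac operator of $S\otimes L$.

\begin{proposition}\label{propgap}
Let $L$ be a Real line bundle on $\tilde W$ with curvature $-i\,Z\lrcorner\,d\!\vol_g$, where $Z=\lambda\nabla t$ and $\lambda$ is a function on $W$ with $|\lambda|\leq\frac{11}{40}$. Then every smooth section $\psi$ of $S\otimes L$ with compact support in the interior of $\tilde W$ satisfies
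\[\int|\psi|^2\leq6000\int|D\psi|^2.\]
\end{proposition}

\begin{proof}
\emph{Step 1: odd test functions.}
The two antilinear maps above combine to an antilinear isometry $J$ of $S\otimes L$ covering $\iota$. It preserves the connection and satisfies
\[J^2=-1,\qquad J\gamma(v)=\gamma(\iota_*v)J.\]
Set $\psi_1=\psi$ and $\psi_2(p)=J\psi(\iota p)$. Regard $\Psi=(\psi_1,\psi_2)$ as a section of $S\otimes L\otimes\C^2$. Since $\|\Psi\|^2=2\|\psi\|^2$ and $\|D\Psi\|^2=2\|D\psi\|^2$, it suffices to prove the estimate for $\Psi$.

Let $\tau_1,\tau_2,\tau_3$ be the Pauli matrices acting on the factor $\C^2$, and let $\rho=|\Psi|$. Define functions $m_l$ and vector fields $n$, $T_l$ by
\[m_l=\frac{\la\tau_l\Psi,\Psi\ra}\rho,\qquad
\la n,v\ra=\frac{\la\gamma(v)\Psi,\Psi\ra}\rho,\qquad
\la T_l,v\ra=\frac{\la\gamma(v)\tau_l\Psi,\Psi\ra}\rho,\]
and extend them by zero where $\Psi=0$. They are homogeneous of degree one in $\Psi$, hence Lipschitz. Their derivatives, and that of $\Psi$, vanish almost everywhere on $\{\Psi=0\}$. So we may compute on $\{\Psi\neq0\}$.

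We have $\psi_1(\iota p)=-J\psi_2(p)$ and $\psi_2(\iota p)=J\psi_1(p)$. Consider the Hermitian $2\times2$ matrices $\la\psi_i,\psi_j\ra$ and $\la\gamma(v)\psi_i,\psi_j\ra$. Replacing $(p,v)$ by $(\iota p,\iota_*v)$ exchanges their diagonal entries and changes the sign of their off-diagonal entries. Their traceless parts are thus odd. This means that \emph{the $m_l$ and the $T_l$ are odd}.

\emph{Step 2: pointwise identities.}
At a given point, the singular value decomposition gives unitary bases of $S\otimes L$ and $\C^2$ in which
\[\Psi=\rho(\cos\beta\;\epsilon_1\otimes\epsilon_1+\sin\beta\;\epsilon_2\otimes\epsilon_2).\]
Unitary changes of basis rotate the $\gamma_i$ and the $\tau_l$. In the rotated frames, $m=n=\rho(0,0,\cos2\beta)$ and $(T_l)=\rho\diag(\sin2\beta,-\sin2\beta,1)$. Hence
\begin{equation}\label{fierz}
|m|=|n|\leq\rho,\qquad\sum_lT_l\otimes T_l=(\rho^2-|n|^2)g+n\otimes n.
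\end{equation}

Let $\alpha=\rho^{-1}\operatorname{Im}\la\nabla\Psi,\Psi\ra$. The Hermitian endomorphism $P=\rho^{-1}\Psi\otimes\Psi^*$ satisfies
\[|\nabla P|^2=2|\nabla\Psi|^2-|\nabla\rho|^2-2|\alpha|^2.\]
The sixteen matrices $1,\tau_l,\gamma_i,\gamma_i\tau_l$ are orthogonal and have squared norm $4$. Their inner products with $P$ are $\rho$ and the components of $m$, $n$ and $T_l$. Therefore
\begin{equation}\label{grad}
\begin{split}
|\nabla m|^2+|\nabla n|^2+\sum_l|\nabla T_l|^2&=4|\nabla P|^2-|\nabla\rho|^2\\
&=8|\nabla\Psi|^2-5|\nabla\rho|^2-8|\alpha|^2.
\end{split}
\end{equation}

We also need the classical formulas for the Dirac current $\rho n$. We have
\[iD\Psi=\sum_j\gamma_j\nabla_j\Psi,\qquad
\gamma_k\,iD\Psi=\nabla_k\Psi+i\sum_{j,l}\varepsilon_{kjl}\gamma_l\nabla_j\Psi.\]
Pair these with $\Psi$, and take the real part of the first and the imaginary part of the second. This gives
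\[|\dv(\rho n)|\leq2\rho|D\Psi|,\qquad|\curl(\rho n)+2\rho\alpha|\leq2\rho|D\Psi|.\]
Set $b_1=|\nabla\rho\times n|/\rho$ and $b_2=|\la\nabla\rho,n\ra|/\rho$. Then $b_1^2+b_2^2\leq|\nabla\rho|^2$, and
\[|\curl n|\leq2|\alpha|+b_1+2|D\Psi|,\qquad|\dv n|\leq b_2+2|D\Psi|.\]
Since $\frac48+\frac15+\frac4{40}=\frac45$ and $\frac15+\frac4{48}<\frac27$, the Cauchy--Schwarz inequality yields
\[\tfrac54|\curl n|^2\leq8|\alpha|^2+5b_1^2+40|D\Psi|^2,\qquad
\tfrac72(\dv n)^2\leq5b_2^2+48|D\Psi|^2.\]
Adding these,
\begin{equation}\label{current}
\tfrac54|\curl n|^2+\tfrac72(\dv n)^2\leq8|\alpha|^2+5|\nabla\rho|^2+88|D\Psi|^2.
\end{equation}

\emph{Step 3: summing the inequalities.}
Add \eqref{ineqS} for the three $m_l$, \eqref{ineqT} for the three $T_l$, and \eqref{ineqN}. By \eqref{fierz}, the terms without derivatives in these three contributions are respectively
\begin{gather*}
\big(\tfrac14+\tfrac54s^2-|a|^2\big)|n|^2,\\
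\big(\tfrac{11}4+\tfrac{43}4s^2-2|a|^2\big)\rho^2+\big(|a|^2-\tfrac32-\tfrac{15}2s^2\big)|n|^2+|an|^2+2s\,a(n,n)-n_t^2,\\
(1+3s^2)|n|^2-|an|^2+s\,a(n,n)-n_t^2.
\end{gather*}
By \eqref{hess}, their sum is
\[\big(\tfrac{11}4+\tfrac{43}4s^2-2|a|^2\big)\rho^2-\big(\tfrac14+\tfrac{25}4s^2\big)|n|^2-2n_t^2+3\Hess t(n,n).\]
The terms with derivatives are given by \eqref{grad}. The Lichnerowicz formula $D^2=\nabla^*\nabla+\frac14\scal-\gamma(Z)$ and \eqref{ric} give
\[8\int|\nabla\Psi|^2=\int8|D\Psi|^2-(4+20s^2-2|a|^2)\rho^2+8\lambda\rho\,n_t.\]
All terms quadratic in $a$ cancel, and we obtain
\begin{multline}\label{main}
\int|\curl n|^2+(\dv n)^2+5|\nabla\rho|^2+8|\alpha|^2\\
+\int\big(\tfrac54+\tfrac{37}4s^2\big)\rho^2+\big(\tfrac14+\tfrac{25}4s^2\big)|n|^2+2n_t^2\\
\leq\int8|D\Psi|^2+\tfrac{11}5\rho|n_t|+3\Hess t(n,n).
\end{multline}

\emph{Step 4: the Hessian term.}
We integrate by parts, using $\Delta t=3s^2$ and $\nabla_nn=\curl n\times n+\frac12\nabla|n|^2$. Since $|n\times\nabla t|^2\leq|n|^2-n_t^2$, we get
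\begin{align*}
3\int\Hess t(n,n)&=\int-3n_t\dv n-3\la\curl n,n\times\nabla t\ra+\tfrac92s^2|n|^2\\
&\leq\int\tfrac92(\dv n)^2+\tfrac12n_t^2+\tfrac94|\curl n|^2+|n|^2-n_t^2+\tfrac92s^2|n|^2.
\end{align*}
Insert this in \eqref{main} and apply \eqref{current}. The terms containing $s^2$ have a favourable sign, and dropping them leaves
\[\int\tfrac54\rho^2-\tfrac34|n|^2+\tfrac52n_t^2\leq\int96|D\Psi|^2+\tfrac{11}5\rho|n_t|.\]
Finally $|n|\leq\rho$ and $\frac{11}5\rho|n_t|\leq\frac52n_t^2+\frac{121}{250}\rho^2$. Hence $\frac2{125}\int\rho^2\leq96\int|D\Psi|^2$, which is the claim.
\end{proof}

\section{A flux bound for stable ends}\label{secflux}

The goal of this section is the following estimate. What matters is that its constant is less than $8\pi$.

\begin{proposition}\label{propflux}
Let $E$ be an end outside a large domain, with $\partial E$ cooriented towards $E$. Then for every $y\notin x(\partial E)$,
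\[\Phi_y(\partial E)\leq\frac{80\pi}{11}.\]
\end{proposition}

We begin with two lemmas which produce the line bundle. In both, $y\notin x(M)$ and $W\subset E$ is as in Lemma \ref{lemband}. Fluxes through $\partial_0W$ and $\partial_1W$ are counted towards infinity.

\begin{lemma}\label{lemflow}
If $0<\Phi'<\Phi_y(\partial E)$, there is a smooth function $\theta:W\to[0,1]$ such that $\theta\nabla t$ is divergence free and has flux $\Phi'$.
\end{lemma}

\begin{proof}
Let $\varphi_\sigma$ be the flow of $\nabla t$. It is complete, and it does not decrease volume because $\Delta t\geq0$. On $\partial E$ consider the measure $\mu=|\la\nabla t,\eta\ra|\,d\mathrm{area}$ and the sets $U_\pm=\{\pm\la\nabla t,\eta\ra>0\}$. Then $\mu(U_+)-\mu(U_-)=\Phi_y(\partial E)$.

Follow the trajectory of each $p\in U_+$ up to, but not including, its first return to $\partial E$, if there is one. These arcs are pairwise disjoint. Let $U\subset U_+$ be the open set of points whose arc reaches $E\setminus W$. The remaining points of $U_+$ are of three kinds.
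\begin{itemize}
\item The arc stays in $W$ for all time. The flow box of length $\sigma$ over the set of such points has volume at least $\sigma$ times its $\mu$-measure. Since $W$ has finite volume, this set is null.
\item The arc returns tangentially to $\partial E$. Such points are critical values of the locally defined projections from $\partial E$ to $U_+$ along trajectories. They form a null set by Sard's theorem.
\item The arc returns at a point of $U_-$. The return map is injective. On each of countably many Borel pieces it is the restriction of a diffeomorphism which does not decrease $\mu$, by Liouville's formula. So these points have measure at most $\mu(U_-)$.
\end{itemize}
Hence $\mu(U)\geq\Phi_y(\partial E)$. Choose $\chi\in C_c^\infty(U)$ with $0\leq\chi\leq1$ and $\int\chi\,d\mu=\Phi'$.

Write $\chi$ as a finite sum of smooth functions $\chi_i\geq0$ with small supports. We can arrange that, for some $\sigma_i>0$, the trajectories starting near $\operatorname{supp}\chi_i$ avoid $\partial E$ at times in $(0,\sigma_i]$ and lie in $E\setminus W$ at time $\sigma_i$. Define
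\[\theta_i(\varphi_\sigma(p))=\chi_i(p)\exp\Big(-\int_0^\sigma\Delta t\,(\varphi_{\sigma'}(p))\,d\sigma'\Big)\]
for $p\in\operatorname{supp}\chi_i$ and $0\leq\sigma\leq\sigma_i$, and set $\theta_i=0$ elsewhere. On $W$ the function $\theta_i$ is smooth and $\dv(\theta_i\nabla t)=0$. Since the arcs are disjoint, $\theta=\sum\theta_i$ is at most $1$.
\end{proof}

\begin{lemma}\label{lembundle}
Let $Z$ be a divergence free vector field on $W$ with flux $2\pi$. There is a Real line bundle on $\tilde W$ with curvature $-i\,Z\lrcorner\,d\!\vol_g$. Its degree on the preimage of $\partial_1W$ is $2$.
\end{lemma}

\begin{proof}
Take a tube $\mathbb D^2\times[0,1]$ in $W$ joining $\partial_0W$ to $\partial_1W$. On one of its two lifts put the pullback of a line bundle with connection on $\mathbb D^2$ which is trivialized near $\partial\mathbb D^2$ and has relative degree one. On the other lift put its conjugate, transported by $\iota$. Extend by the trivial bundle with complex conjugation. This is a Real line bundle with curvature $-i\,Z_0\lrcorner\,d\!\vol_g$, where $Z_0$ is a divergence free field on $W$. With the right orientation of $\mathbb D^2$, its flux is $2\pi$.

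The closed form $\Omega=(Z-Z_0)\lrcorner\,d\!\vol_g$ satisfies $\iota^*\Omega=-\Omega$. We claim that it is exact. By Poincar\'e duality it suffices to show that $\int_{\tilde W}\beta(Z-Z_0)=0$ for every closed $1$-form $\beta$ with compact support in the interior of $\tilde W$. Only the $\iota$-invariant part of $\beta$ contributes. By Lemma \ref{lemband}, that part is $du$ with $u$ constant on each $\partial_iW$. The integral then vanishes because $Z-Z_0$ has zero flux.

So $\Omega=d\zeta$, and we may assume $\iota^*\zeta=-\zeta$. Adding $-i\zeta$ to the connection preserves the Real structure and gives the required curvature. The flux of $Z$ through the preimage of $\partial_1W$ is $4\pi$, so the degree is $2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propflux}]
The set $x(M)$ has measure zero and $\Phi_y(\partial E)$ is continuous in $y$. So we may assume $y\notin x(M)$. Suppose that $\Phi_y(\partial E)>80\pi/11$.

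Since $g$ is complete, we can choose $W$ so that $\ell=d_g(\partial_0W,\partial_1W)$ is as large as we wish. Apply Lemma \ref{lemflow} with $\Phi'=80\pi/11$. The field $Z=\frac{11}{40}\theta\nabla t$ has flux $2\pi$. Lemma \ref{lembundle} then gives a bundle $L$ to which Proposition \ref{propgap} applies.

Attach half-cylinders to $\partial\tilde W$. Extend the metric, the spin structure and $L$, to obtain a complete manifold $Y$. Choose a smooth function $h:Y\to[0,1]$ with $|\nabla h|\leq2/\ell$, equal to $0$ near and beyond the preimage of $\partial_0W$, and equal to $1$ near and beyond the preimage of $\partial_1W$. Composing $h$ with fixed functions of one variable gives $\phi,\chi_1,\chi_2$ such that:
\begin{itemize}
\item $\phi=-1$ where $h\leq\frac13$, and $\phi=1$ where $h\geq\frac23$;
\item $\chi_1^2+\chi_2^2=1$, $\chi_2=0$ where $\frac13\leq h\leq\frac23$, and $\chi_1$ is supported in $\{\frac16\leq h\leq\frac56\}$;
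\item all three gradients are at most $C/\ell$, with $C$ a universal constant.
\end{itemize}
For a compactly supported section $\psi$ on $Y$ we get
\begin{align*}
\|(D\pm i\phi)\psi\|^2&\geq\|D\psi\|^2+\|\phi\psi\|^2-\tfrac C\ell\|\psi\|^2\\
&\geq\|D(\chi_1\psi)\|^2+\|\chi_2\psi\|^2-\big(\tfrac C\ell+\tfrac{2C^2}{\ell^2}\big)\|\psi\|^2\\
&\geq\big(\tfrac1{6000}-\tfrac C\ell-\tfrac{2C^2}{\ell^2}\big)\|\psi\|^2.
\end{align*}
The second line uses $\sum_j|D(\chi_j\psi)|^2=|D\psi|^2+\sum_j|\nabla\chi_j|^2|\psi|^2$, and the third uses Proposition \ref{propgap}.

Since $Y$ is complete, it follows that for large $\ell$ both $D+i\phi$ and its adjoint have trivial kernel. But the index is $\pm2$, by Theorem \ref{thmCallias} and Lemma \ref{lembundle}. This is a contradiction.
\end{proof}

\section{Hypersurfaces of finite index}\label{secindex}

We return to the metric $g_0$.

\begin{proof}[Proof of Theorem \ref{thmindex}]
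The bound on $k$ is Lemma \ref{lemH1}.

\emph{Volume growth and properness.}
Apply \eqref{mono} and Proposition \ref{propflux} along an exhaustion by large domains. For every $y\notin x(M)$ this gives
\[3\int_M\frac{\la x-y,\nu\ra^2}{|x-y|^5}\leq8\pi k.\]
Integrate over $y\in B_{2R}$. For $x\in B_R$, the integral of the integrand over $y\in B_R(x)$ is a universal positive constant times $R$. Hence $\vol(x^{-1}(B_R))\leq CkR^3$. Since $M$ is complete and its unit balls have volume bounded below, $x$ is proper.

\emph{The ends are two-sided.}
Fix an end $E$ outside a large domain. Suppose that $z\notin x(\partial E)$ has two preimages in $E$. Choose $W\subset E$ as in Lemma \ref{lemband}, containing $E\cap x^{-1}(z)$ in its interior. By \eqref{mono} and Proposition \ref{propflux},
\[8\pi\leq\Phi_z(\partial_1W)-\Phi_z(\partial E)\leq\frac{80\pi}{11}+O(|z|^{-2}).\]
This is impossible when $|z|$ is large. So for some $R_0$, the set $E\cap\{|x|>R_0\}$ is properly embedded in the simply connected manifold $\R^4\setminus\bar B_{R_0}$. It is therefore two-sided, and it is stable in the usual two-sided sense.

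\emph{Tangent cones at infinity.}
The rest of the proof follows classical lines, compare \cite{Tysk}. By Theorem \ref{thmSSY}, $|A|\leq C/|x|$ far out on $E$. For large regular values $R$ of $|x|$, the divergence theorem gives
\[3\vol(E\cap\{|x|\leq R\})=R^3\,\Phi_0(E\cap\{|x|=R\})+O(1).\]
By \eqref{mono} and Proposition \ref{propflux}, the flux on the right is at most $80\pi/11$. So $E$ has density at most $20/11$ at infinity.

Every sequence of blow-downs of $E$ thus has a subsequence which converges smoothly away from the origin to a nonempty immersed minimal cone of density less than $2$. By monotonicity its link is connected and embedded, and the multiplicity is one. The cone is stable, so it is a hyperplane by Theorem \ref{thmSSY}. Consequently $E$ has density one and $|x||A|\to0$. Moreover, for large $R$ the set $E\cap\{|x|=R\}$ is a sphere of diameter $O(R)$, along which $|\nabla|x||$ is close to $1$.

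\emph{Curvature decay.}
The Simons inequality in the form of \cite{SSY} reads
\[|A|\Delta|A|+|A|^4\geq\tfrac23|\nabla|A||^2.\]
So $u=|A|^{1/3}$ satisfies $\Delta u+\frac13|A|^2u\geq0$ wherever $u>0$. For $0<\sigma<1$ we have $\Delta|x|^{-\sigma}\leq-\sigma(1-\sigma)|x|^{-\sigma-2}$. Since $|x||A|\to0$, there is $R_1$ such that all the functions
\[b=C|x|^{-5/6}+\varepsilon|x|^{-1/6},\qquad C,\varepsilon>0,\]
satisfy $\Delta b+\frac13|A|^2b<0$ on $E\cap\{|x|\geq R_1\}$. Fix $C$ so that $u\leq C|x|^{-5/6}$ on $\{|x|=R_1\}$. The quotient $u/b$ tends to zero at infinity and has no positive interior maximum, so $u\leq b$. Letting $\varepsilon\to0$ gives $|A|=O(|x|^{-5/2})$. In particular $\int_M|A|^3<\infty$.

It follows that $\nu$ converges at infinity on $E$, at the rate $|x|^{-3/2}$. Since the multiplicity is one, $E$ is, outside a compact set, the graph of a function $h(w)$ over the exterior of a ball in a hyperplane. Interior estimates give
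\begin{equation}\label{decay}
\partial^jh=O(|w|^{-1/2-j}),\qquad j\geq1.
\end{equation}
In particular $h$ has a finite limit at infinity. The density of $M$ at infinity is $k$, and the stated volume bound follows by monotonicity.
\end{proof}

\section{Stable hypersurfaces}\label{secstable}

In the two-sided case a stable hypersurface has only one end \cite{CSZ}, but that argument uses an even test function. We will show instead that there are at most two ends, which is enough. We first record the behaviour of harmonic functions on a graphical end satisfying \eqref{decay}.

\begin{lemma}\label{lemexp}
Let $v$ be a nonconstant harmonic function on such an end, with a finite limit $v_\infty$ at infinity. There are an integer $d(v)\geq1$ and a nonzero harmonic function $H_v$ on $\R^3\setminus\{0\}$, homogeneous of degree $-d(v)$, such that
\[R^{d(v)}\big(v(Rw)-v_\infty\big)\longrightarrow H_v(w)\]
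in $C^2_{\mathrm{loc}}(\R^3\setminus\{0\})$ as $R\to\infty$.
\end{lemma}

\begin{proof}
By \eqref{decay}, $g_0=\delta+O(|w|^{-3})$, with the corresponding bounds on derivatives. So $|w|^{-1}-|w|^{-2}$ is superharmonic far out, and $v-v_\infty=O(|w|^{-1})$ by the maximum principle.

In the coordinate $z=w/|w|^2$, the metric $\hat g=|z|^4g_0=\delta+O(|z|^3)$ extends to a $C^2$ metric across $z=0$. The bounded function $\hat v=|w|(v-v_\infty)$ solves
\[\Delta_{\hat g}\hat v=V\hat v,\qquad V=|z|\,\Delta_{\hat g}|z|^{-1}=O(|z|),\]
and $V$ is Lipschitz. The singularity at $0$ is removable. By strong unique continuation \cite{Aro}, $\hat v$ does not vanish to infinite order at $0$. By Bers's theorem \cite{Bers}, it is then asymptotic to a nonzero homogeneous harmonic polynomial. Inverting back gives locally uniform convergence, and interior estimates give convergence in $C^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmstable}]
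Suppose that $M$ is complete, connected, one-sided and stable. Theorem \ref{thmindex} applies with $I=0$. Let $E_1,\dots,E_k$ be the ends. We first show that $k\leq2$, so assume $k\geq3$.

For $\xi\in\R^k$ there is a harmonic function $v_\xi$ on $M$ with $v_\xi=\xi_j+O(|w|^{-1})$ on $E_j$. It is obtained by solving Dirichlet problems on an exhaustion and using the barrier from Lemma \ref{lemexp}. It is unique, so it depends linearly on $\xi$. Its gradient is $O(|w|^{-2})$, so $\nabla v_\xi\in\mathcal H$. Since $I=0$, Lemma \ref{lemharm} shows that $\Hess v_\xi$ commutes with $A$.

Let $h$ be the height function of $E_1$ over its hyperplane. It is harmonic on $M$, and it is nonconstant on $E_1$ because $M$ is analytic and not flat. Its Hessian is pointwise a multiple of $A$, so it commutes with $\Hess v_\xi$. If $v_\xi$ is nonconstant on $M$, then it is nonconstant on $E_1$ by analyticity. Lemma \ref{lemexp} on $E_1$ then shows that the Euclidean Hessians of $H_h$ and $H_{v_\xi}$ commute.

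Now let $H$ be a nonzero homogeneous harmonic function of degree $-d\leq-1$ whose Hessian commutes with that of $1/|w|$. The radial direction is a simple eigendirection of the latter, so $(\partial^2H)w$ is parallel to $w$. By Euler's identity $(\partial^2H)w=-(d+1)\,\partial H$. So $H$ is radial and $d=1$. A homogeneous harmonic function of degree $-1$ is a multiple of $1/|w|$. Thus, for every nonconstant $v_\xi$,
\begin{equation}\label{degrees}
d(v_\xi)=1\quad\Longleftrightarrow\quad d(h)=1.
\end{equation}

For $\xi=(0,1,\dots,1)$ the function $v_\xi$ is positive and tends to zero on $E_1$. So $H_{v_\xi}\geq0$, which forces $d(v_\xi)=1$. Hence $d(h)=1$. On the other hand, the space $\{\xi_1=0\}$ has dimension at least two. It therefore contains some $\xi\neq0$ for which $|w|v_\xi\to0$ on $E_1$. This $v_\xi$ is nonconstant and has $d(v_\xi)\geq2$, contradicting \eqref{degrees}. So $k\leq2$.

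Each end has density one, so \eqref{mono} gives, for every $z\in\R^4$,
\[4\pi\,\#x^{-1}(z)+3\int_M\frac{\la x-z,\nu\ra^2}{|x-z|^5}=4\pi k\leq8\pi.\]
If some $z$ had two preimages, then $\la x-z,\nu\ra$ would vanish identically. Then $M$ would be a cone which is smooth at its vertex, hence flat and two-sided. So $x$ is injective. A properly embedded hypersurface of $\R^4$ is two-sided, which is the final contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corcurv}]
Suppose the estimate fails along a sequence $M_j$. The usual point-picking argument gives rescalings of $M_j$, by factors tending to infinity, with $|A|(p_j)=1$ and $|A|\leq2$ on intrinsic balls about $p_j$ whose radii tend to infinity. The rescaled ambient manifolds converge to $\R^4$. A subsequence of the immersions converges, in the pointed smooth sense, to a complete connected minimal immersion $M_\infty\to\R^4$ which is not flat.

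Each compact domain of $M_\infty$ embeds in $M_j$ for large $j$, and these embeddings identify the normal bundles. So $M_\infty$ is stable. It is two-sided by Theorem \ref{thmstable}, and then flat by \cite[Theorem 1]{CL}. This is a contradiction.
\end{proof}

\begin{remark}
For two-sided hypersurfaces, the constant in Corollary \ref{corcurv} depends only on a bound for the sectional curvature of $N$ \cite{CLS}. This fails for one-sided hypersurfaces. The stable helicoidal M\"obius strip in $\R^3/\mathbb Z$ \cite{Ros}, multiplied by a line, is complete, stable and not totally geodesic in a flat $4$-manifold, and it can be scaled down at will.
\end{remark}

\end{document}
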